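\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{conjecture}{Conjecture}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title[Hyperbolic $3$-manifolds of a given volume]{On the growth of the number of hyperbolic $3$-manifolds of a given volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that at most $\exp(v^A)$ hyperbolic $3$-manifolds have any given volume $v\ge2$, where $A$ is an absolute constant. Covering spaces give $v^{cv}$ manifolds of volume $v$ for arbitrarily large $v$, so the bound is optimal apart from the value of $A$.
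\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main theorem}
Hyperbolic $3$-manifolds are taken to be connected, orientable, complete and of finite volume, and are counted up to isometry. We begin with a classical result \cite{Th,Gr}.

\begin{theorem}[J{\o}rgensen--Thurston]
For every $v$, the number $N(v)$ of hyperbolic $3$-manifolds of volume $v$ is finite.
\end{theorem}

The proof is by compactness and gives no bound. The function $N$ is very irregular. Hodgson and Masai \cite{HM} found infinitely many $v$ with $N(v)=1$. On the other hand, the covers of a manifold whose group has a non-abelian free quotient show that
\begin{equation}\label{lower}
\max_{v\le V}N(v)\ge V^{cV}
\end{equation}
for some $c>0$ and all large $V$ \cite{BGLM,BGLS}. Millichap \cite{Mi} gave further examples with this growth.

A matching upper bound $V^{CV}$ is known in dimensions at least four \cite{BGLM}, and for arithmetic $3$-manifolds \cite{BGLS}. In both cases only finitely many manifolds have volume at most $V$, and one counts them all. For general $3$-manifolds this fails because of Dehn filling, and the following questions arise.

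\begin{question}[Gromov \cite{Gr}]\label{q1}
Is $N$ bounded on bounded intervals?
\end{question}
\begin{question}[\cite{HM,Mi}]\label{q2}
How fast can $N(v)$ grow with $v$?
\end{question}

The closest earlier results concern the fillings of one fixed manifold with one cusp. Jeon \cite{J} bounded the number of fillings of equal volume when the cusp shape is quadratic. For the other cusp shapes, Jeon and Oh \cite{JO} showed that $O_\epsilon((|p|+|q|)^\epsilon)$ fillings share the volume of the $(p,q)$-filling. We know of no explicit upper bound for $N(v)$ in the literature. We prove the following.

\begin{theorem}\label{main}
There is an absolute constant $A$ such that $N(v)\le\exp(V^A)$ whenever $v\le V$ and $V\ge2$.
\end{theorem}

Together with \eqref{lower}, this answers Question \ref{q2} up to the exponent.

\begin{corollary}
As $V\to\infty$, $\ \log\log\max_{v\le V}N(v)\asymp\log V$.
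\end{corollary}

Theorem \ref{main} also contains a positive answer to Question \ref{q1}. Since filling decreases volume, it gives the last conjecture of \cite{J} as well, with fillings counted as manifolds and with a constant depending only on the volume of the cusped manifold. We have not computed $A$.

We deduce Theorem \ref{main} from a statement in which the volumes need only be close. The systole is the length of a shortest closed geodesic.

\begin{theorem}\label{spacing}
There is an absolute constant $A$ with the following property. Let $V\ge2$, $0<s\le1/2$ and $K=\exp(V^A)$. Among the hyperbolic $3$-manifolds of volume at most $V$ and systole at least $s$, at most $K$ have their volume in any given interval of length $s^K$.
\end{theorem}

\subsection{Two obstacles}
By Neumann and Zagier \cite{NZ}, filling along slopes of large normalized lengths $L_j$ lowers the volume by about $\pi^2\sum L_j^{-2}$. This expression can take one value at arbitrarily many lattice points, so any bound must use the transcendence of the volume function. Jeon \cite{J} proposed using the Pila--Wilkie theorem \cite{PW} for this, but its bound grows with the slopes.

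The second obstacle is the number of cusps, which can be proportional to $V$. Point counting proceeds by cutting down an algebraic variety one dimension at a time. If each step raises the degrees to a fixed power, the final bound is doubly exponential in $V$. To reach $\exp(V^A)$, each step must be \emph{linear} in the degrees of the equations found so far.

\subsection{Proof highlights}
Every manifold of volume at most $V$ is a long filling of one of $\exp(V^{O(1)})$ manifolds. A theorem of Hodgson and Kerckhoff and the Schwarz lemma give uniform analytic control of their volume functions. Suppose that the slopes with a given volume lie on a variety $Y$, cut out in degree $d$, and satisfy no further equation of degree $Cd$. We reach a contradiction as follows.

\begin{enumerate}
\item The box principle gives equations for $Y$ of degree and logarithmic height $O(d)$ which are generically of full rank.
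\item The volume is not constant along any algebraic curve of slopes. This follows from the positivity of the Neumann--Zagier symplectic form.
\item The volume satisfies a differential system over $\Z$. With (1), this turns (2) into a lower bound, linear in $d$ on the logarithmic scale, for the variation of the volume along $Y$ near most of our slopes.
\item The box principle gives a polynomial in the slopes and the volume which is too small on $Y$ to be compatible with (3).
\end{enumerate}

Step (4) is a version of the method of Bombieri and Pila \cite{BP}, in the Thue--Siegel form used by Wilkie \cite{Wi}. That one hypersurface suffices on a very wide domain is an idea from \cite{BN,BK}. Step (2) uses the differential forms of Ax \cite{Ax}. The combination of a differential equation with a Liouville inequality in (3) goes back to Kolchin \cite{Ko}, and was used for point counting by Binyamini \cite{Bi}. Step (1) uses the Hilbert function comparison of Chardin and Philippon \cite{CP}.

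\subsection{Outline of the paper}
Section \ref{back} states the results we quote. Section \ref{prelim} contains the geometric and algebraic lemmas. Section \ref{count} proves a general counting theorem, and Section \ref{pf} applies it to the volume. Section \ref{conj} discusses what remains open. Constants in $O(\cdot)$ are absolute, and $\ii=\sqrt{-1}$.

\section{Background}\label{back}

\subsection{The deformation space}
Let $\M$ be a hyperbolic $3$-manifold with $n$ cusps. On the $j$-th cusp choose a basis $\mu_j,\lambda_j$ whose cusp shape $\tau_j$ lies in the standard fundamental domain. For $c_j=(p_j,q_j)\in\R^2$ put
\[
z_j=\frac{p_j+q_j\tau_j}{\sqrt{\im\tau_j}},\qquad L_j=|z_j|.
\]
We allow $c_j=\infty$, with $L_j=\infty$. Let $\mathcal H$ be the ball of all $c=(c_1,\dots,c_n)$ with $\sum L_j^{-2}<7.6^{-2}$. Call $c$ a \emph{filling} if each $c_j$ is $\infty$ or a primitive integer vector.

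\begin{theorem}[Hodgson--Kerckhoff {\cite[Theorems 1.2, 5.2, 5.3]{HK}}]\label{HK}
Thurston's deformation of the complete structure extends to a family of irreducible representations $\rho_c:\pi_1\M\to SL_2(\C)$, $c\in\mathcal H$. It is continuous up to conjugation, the logarithmic holonomies $u_j,v_j$ of $\mu_j,\lambda_j$ are continuous, and the following hold.
\begin{enumerate}
\item If $c_j\ne\infty$, then $p_ju_j+q_jv_j=2\pi\ii$ and $\im(\bar u_jv_j)>0$. If $c_j=\infty$, the cusp is complete and $u_j=v_j=0$.
\item If $c$ is a filling, $\rho_c$ gives the hyperbolic structure of the filled manifold $\M(c)$.
\item The scheme $\operatorname{Hom}(\pi_1\M,SL_2)$ is smooth of dimension $n+3$ at $\rho_c$. With $c$ held fixed, the functions $p_ju_j+q_jv_j$ (for $c_j\ne\infty$) and $\tr\rho(\mu_j)$ (for $c_j=\infty$) are local coordinates modulo conjugation.
\end{enumerate}
\end{theorem}

The structures are obtained by lifting rays in $\mathcal H$ through a local homeomorphism, which gives the continuity. The statements in \cite{HK} are displayed for finite coefficients. A cusp left complete is a boundary torus of infinite tube radius; see the remark following \cite[Theorem 5.3]{HK}. Such a torus has zero visual area and does not enter the estimates.

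We use the following facts from \cite{NZ} and the Schl\"afli formula. The $u_j$ are coordinates near the complete structure. Where $u_j=0$, the limit of $v_j/u_j$ is the shape of the $j$-th cusp. On the deformation space,
\begin{equation}\label{lagr}
\sum_j du_j\wedge dv_j=0.
\end{equation}
With $u^*=\bar u$ and $v^*=\bar v$, put
\begin{equation}\label{omega}
\omega=\sum_j(v_j+v_j^*)\,d(u_j-u_j^*)-(u_j+u_j^*)\,d(v_j-v_j^*).
\end{equation}
This form is closed. If $\Theta$ is the primitive of $\omega/8\ii$ vanishing at the complete structure, then $\vol\M(c)=\vol\M+\Theta(c)$ for fillings $c$. Along a path $(c_j/t_j)_j$ we have
\begin{equation}\label{schl}
d\Theta=-\tfrac12\sum_j\im(\bar u_jv_j)\,dt_j/t_j.
\end{equation}
The $j$-th core geodesic of $\M(c)$ has length $\im(\bar u_jv_j)/2\pi$.

\begin{theorem}[Futer--Purcell--Schleimer {\cite[Corollary 6.13]{FPS}}]\label{drill}
If a simple closed geodesic of length $\ell\le0.09$ is removed from a hyperbolic $3$-manifold, the complement is hyperbolic, and the normalized length $L$ of the meridian satisfies $L^2>2\pi/\ell-17$.
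\end{theorem}

\subsection{Semialgebraic sets}
Let $D\ge2$ and $T\ge1$. An integer polynomial has \emph{complexity} $(D,T)$ if its degree is at most $D$ and its coefficients have modulus at most $e^T$. A semialgebraic set has complexity $(D,T)$ if it is a Boolean combination of sign conditions on at most $D$ such polynomials. We identify $\C$ with $\R^2$.

\begin{theorem}[{\cite[Theorems 14.16 and 16.13, Algorithm 14.1]{BPR}}]\label{QE}\leavevmode
\begin{enumerate}
\item The coordinate projections and the connected components of a subset of $\R^k$ of complexity $(D,T)$ have complexity $(D',D'T)$, where $D'\le D^{k^{O(1)}}$.
\item Let $\mathcal Q$ be a set of at most $D$ real polynomials of degree at most $D$ in $y\in\R^k$ and any number of parameters. There are at most $D^{O(k)}$ polynomials in the parameters, of degree at most $D^{O(k)}$, with the following property. On a connected set of parameters where their signs are constant, the set of sign conditions realized by $\mathcal Q$ on $\R^k$ is constant.
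\end{enumerate}
\end{theorem}

A nonzero boundary point of a subset of $\R$ of complexity $(D,T)$ is a root of a defining polynomial. Its modulus therefore lies between $e^{-T-1}$ and $e^{T+1}$.

\subsection{Hilbert functions}
Give the variables $x_1,\dots,x_r$ positive integer weights $w_1,\dots,w_r$. The \emph{weight} of a polynomial is its weighted degree. For an ideal $\mathfrak q$, let $H_{\mathfrak q}(t)$ be the dimension of the polynomials of weight at most $t$ modulo $\mathfrak q$, and write $H_Y=H_{I(Y)}$. For every positive integer $\lambda$,
\begin{equation}\label{doubling}
H_{\mathfrak q}(\lambda t)\le\lambda^rH_{\mathfrak q}(t).
\end{equation}
Indeed, the standard monomials for an order refining the weight are closed under division, and the map $\alpha\mapsto\lfloor\alpha/\lambda\rfloor$ on exponents is at most $\lambda^r$-to-one.

\begin{theorem}\label{hilb}
Suppose that all weights are $1$.
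\begin{enumerate}
\item \textup{(Chardin \cite{Ch})} If $X$ is a variety of pure dimension $m$, then $H_X(t)\le\deg X\binom{t+m}{m}$.
\item \textup{(Scheja--Storch \cite{SS}; see also \cite{CP})} Take $r$ polynomials of degree at most $d$ in $r$ variables over a field. The product of the local rings of the scheme they define, at any set of its isolated points, is spanned by polynomials of degree at most $rd$.
\end{enumerate}
\end{theorem}

Part (2) holds because the Bezoutian, which has degree at most $r(d-1)$, gives a pair of dual bases of this product.

\section{Preliminary lemmas}\label{prelim}

\subsection{A uniform Neumann--Zagier chart}
Fix a presentation of $\pi_1\M$. Let $\mathcal R\subset\C^{k_0}$ be the following affine scheme over $\Z$. Its coordinates are the matrix entries of the generators, and $m_j,m_j',\ell_j,\ell_j',s_j,s_j'$ for each cusp. Its equations say that $\rho$ is a homomorphism to $SL_2$ and that
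\[
m_jm_j'=\ell_j\ell_j'=1,\quad m_j+m_j'=\tr\rho(\mu_j),\quad
\rho(\lambda_j)=s_jI+s_j'\rho(\mu_j),\quad \ell_j=s_j+s_j'm_j .
\]
Each $c\in\mathcal H$ gives a conjugacy class of points of $\mathcal R$ with $m_j^2=e^{u_j}$ and $\ell_j^2=e^{v_j}$. We say that these points lie \emph{over} $c$.

If $c_j\neq\infty$, then $u_j\notin2\pi\ii\Z$, since otherwise $\mu_j$ would be an integer multiple of the longer vector $c_j$. So $\rho_c(\mu_j)$ is never scalar, and $s_j,s_j'$ are regular functions of $\rho$. By Theorem \ref{HK}(3), $\mathcal R$ is smooth of dimension $n+3$ over $\mathcal H$. The map from $\mathcal H$ to $\mathcal R$ modulo conjugation is locally injective, because $(u,v)$ determines $c$. It is therefore a local homeomorphism, and makes $\mathcal H$ a complex manifold on which $u,v$ are holomorphic.

Define linear coordinates $a_j,b_j$ in place of $u_j,v_j$ by the identity $p_ju_j+q_jv_j=a_jz_j+b_j\bar z_j$ in $(p_j,q_j)$. Then $\im(\bar u_jv_j)=|a_j|^2-|b_j|^2$.

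\begin{lemma}\label{chart}\leavevmode
\begin{enumerate}
\item The map $a$ identifies an open subset of $\mathcal H$ with the ball $\B=\{|a|<0.4\}\subset\C^n$. On it $b_j=a_j\beta_j(a)$, with $\beta_j$ holomorphic and $|\beta_j|\le|a|/0.4$.
\item On $\B'=\{|a|\le0.04\}$ we have $|\beta_j|\le0.1$ and $\|\partial b/\partial a\|\le0.4$. In particular, $\sum_j\im(\overline{\dot u_j}\dot v_j)>0$ for every nonzero tangent vector.
\item If $\sum L_j^{-2}\le200^{-2}$, then $c\in\B'$ and $|a_j|\le7/L_j$, and $32\le L_j^2\im(\bar u_jv_j)\le49$ for finite $c_j$. If $c'$ is obtained from $c$ by replacing $c_j$ with $\infty$ for $j\in I$, then
\[
8\sum_{j\in I}L_j^{-2}\le\Theta(c')-\Theta(c)\le13\sum_{j\in I}L_j^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For finite $c_j$ we have $|b_j|<|a_j|$ and $a_jz_j+b_j\bar z_j=2\pi\ii$. Hence $|a_j|\ge\pi/L_j$. Since $\pi/7.6>0.4$, the map $a$ is proper over $\B$. Its fibers are finite, because $(u,v)$ is injective. The fiber over $0$ is the complete structure alone, where $a$ is unramified. So $a$ is biholomorphic over $\B$. The function $b_j/a_j$ is bounded by $1$, so it extends across $a_j=0$, and it vanishes at the origin. The Schwarz lemma gives (1).

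We have $|b|\le0.016$ for $|a|\le0.08$, and Cauchy's inequality gives (2).

As long as $c/t$ lies in $\B'$, we have $2\pi t/1.1\le|a_j|L_j\le2\pi t/0.9$. For $t\le1$ this keeps $|a|\le7/200$, so the path does not leave $\B'$. The bounds on $\im(\bar u_jv_j)=|a_j|^2(1-|\beta_j|^2)$ follow. Integrating \eqref{schl} gives the last assertion.
\end{proof}

\subsection{Reduction to long fillings}
From now on, $V$ is a sufficiently large integer.

\begin{lemma}\label{parents}
There is a set $\mathcal P$ of at most $\exp(V^4)$ hyperbolic $3$-manifolds with the following properties.
\begin{enumerate}
\item Every hyperbolic $3$-manifold of volume at most $V-1$ is a filling $\M(c)$ with $\M\in\mathcal P$ and all $L_j\ge e^{V^2}$.
\item Each $\M\in\mathcal P$ has $n\le V$ cusps, and $|\tau_j|=O(V)$. Its group has a presentation with $O(V)$ generators and relators, in which the relators and the $\mu_j,\lambda_j$ have length at most $\exp(V^3)$.
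\end{enumerate}
\end{lemma}

\begin{proof}
Put $\epsilon_0=e^{-3V^2}$. Let $\mathcal P$ consist of the manifolds of volume at most $V$ and systole at least $\epsilon_0$.

Given a manifold of volume at most $V-1$, drill out a shortest geodesic as long as its length is less than $\epsilon_0$. By Theorem \ref{drill} and Lemma \ref{chart}, each step creates a cusp whose meridian has length at least $\epsilon_0^{-1/2}$, and adds at most $13\epsilon_0$ to the volume. A manifold with $n$ cusps has volume more than $1.01n$ \cite{Ad}. So the process stops in $\mathcal P$ after fewer than $V$ steps. Undoing one step changes the flat structure of each other cusp from $z_j$ to $z_j+\beta_j\bar z_j$, where $\beta_j=O(\epsilon_0^{1/2})$. Hence all the meridians finally have length at least $\epsilon_0^{-1/2}/2$. This proves (1).

Let $\M\in\mathcal P$. Remove standard neighborhoods of its cusps and of its geodesics shorter than a small absolute constant, as in \cite[Chapter 5]{Th}. This leaves a compact manifold $X$ of uniformly bounded geometry. Its boundary consists of $O(V)$ flat tori, of area $O(V)$ and with injectivity radius bounded below. Each torus thus has a reduced basis of length $O(V)$, which gives $|\tau_j|=O(V)$.

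The $2$-skeleton of the Rips complex of a net in $X$, at a small absolute scale, has fundamental group $\pi_1X$. It has $O(V)$ cells and bounded valence, and the reduced bases are represented by edge loops of length $O(V)$. A removed tube of radius $R$ satisfies $\pi\epsilon_0\sinh^2R\le V$. So the coordinates of its meridian in the reduced basis are at most $e^{2V^2}$. Killing these meridians gives the required presentation. There are $\exp(O(V^3))$ choices for the complex, the edge loops and the coordinates. They determine $\M$ by Mostow--Prasad rigidity.
\end{proof}

\subsection{Approximation by rational functions}
Fix $\M\in\mathcal P$, an index $j_1\le n$, and integers $V^2\le w_1\le\dots\le w_{j_1}$. Give $p_j$ and $q_j$ the weight $w_j$, and put $\varepsilon=1/(100V)$. Let $\mathcal N_j\subset\C^{2j}$ be the union of the open unit polydiscs centered at the real points $(c_1,\dots,c_j)$ with
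\begin{equation}\label{weights}
w_l\le\log L_l\le(1+\varepsilon)w_l\qquad(l\le j).
\end{equation}

\begin{lemma}\label{approx}
There is an open set $\Omega\supset\mathcal N_{j_1}$ with the following properties.
\begin{enumerate}
\item The map $a(c_1,\dots,c_{j_1},\infty,\dots,\infty)$ and its conjugate extend to holomorphic maps $a,a^*$ on $\Omega$, with coordinates bounded by $e^{-V^2/2}$.
\item For each $t\ge w_{j_1}$ there is a function $\mathcal D:\mathcal N_{j_1}\to\C^*$ such that every holomorphic $f$ with $|f|\le1$ on $\Omega$ is within $e^{-t}$ on $\mathcal N_{j_1}$ of $\Pi/\mathcal D$, for some polynomial $\Pi$ of weight at most $V^{2j_1}t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_j^*$ be the complex linear form in $(p_j,q_j)$ which equals $\bar z_j$ at real points. We solve the equations
\begin{equation}\label{fill}
a_j\bigl(z_j+z_j^*\beta_j(a)\bigr)=2\pi\ii
\end{equation}
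one at a time. Put $\delta_0=1/(10V)$ and $\delta_j=\delta_{j-1}e^{-7\varepsilon w_j}$, so that $\delta_j\ge2e^{-w_j/2}$. We construct open sets $\Omega_j\supset\mathcal N_j$, invariant under conjugation, starting with a point $\Omega_0$. On $\Omega_j\times\{|a_l|<\delta_j\text{ for }l>j\}$, the first $j$ equations will have a holomorphic solution with $|a_l|\le e^{-w_l/2}$ for $l\le j$.

Suppose this is done for $j-1$. Substituting the solution into $\beta_j$ gives a function $\tilde\beta$ bounded by $0.1$. Let $\beta^0$ be its value at $a_j=\dots=a_n=0$, a function on $\Omega_{j-1}$. Put $\beta^{0*}(x)=\overline{\beta^0(\bar x)}$ and
\[
Z=z_j+\beta^0z_j^*,\qquad Z^*=z_j^*+\beta^{0*}z_j .
\]
Let $\Omega_j$ be the set over $\Omega_{j-1}$ where $\log|Z|$ and $\log|Z^*|$ differ from $w_j$ by less than $3\varepsilon w_j$. On $\mathcal N_j$ they differ from $w_j$ by at most $2\varepsilon w_j$.

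On $\Omega_j$ we have $|z_j^*/Z|\le2e^{6\varepsilon w_j}$. If $|a_l|\le\delta_j$ for $l\ge j$, the Schwarz lemma gives $|\tilde\beta-\beta^0|\le e^{-7\varepsilon w_j}$. Equation \eqref{fill} reads
\[
a_j=\frac{2\pi\ii}{Z+z_j^*(\tilde\beta-\beta^0)},
\]
and the right side has modulus at most $4\pi/|Z|\le e^{-w_j/2}$. By Rouch\'e's theorem there is a unique solution in $|a_j|<\delta_j$, and it is holomorphic in the other variables. Take $\Omega=\Omega_{j_1}$, set $a_l=0$ for $l>j_1$, and put $a^*(x)=\overline{a(\bar x)}$. At a real point $x$, the resulting point of $\B$ has coefficient $(x,\infty,\dots,\infty)$. This proves (1).

We prove (2) for $\Omega_j$ by induction on $j$. Expand $f$ in a Laurent series in $Ze^{-w_j}$ and $Z^*e^{-w_j}$. The coefficients are holomorphic on $\Omega_{j-1}$. On $\mathcal N_j$, the term with exponents $\alpha,\alpha'$ is at most $e^{-\varepsilon w_j(|\alpha|+|\alpha'|)}$. Keeping the terms with $|\alpha|,|\alpha'|\le s=\lceil2t/(\varepsilon w_j)\rceil$ makes an error of at most $e^{-t}/2$.

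After multiplication by $(ZZ^*)^s$, the truncated sum is a polynomial in $p_j,q_j$ of weight at most $4sw_j=O(Vt)$. Its coefficients are holomorphic on $\Omega_{j-1}$ and bounded by $e^{O(Vt)}$. Its monomials are bounded by $e^{O(Vt)}$ on $\mathcal N_j$, where also $|ZZ^*|\ge1$. Approximate the coefficients by the induction hypothesis with parameter $O(Vt)$, and multiply the common denominator by $(ZZ^*)^s$. The numerator has weight $O(V^{2j-1}t)\le V^{2j}t$.
\end{proof}

\subsection{A differential system for the volume}\label{system}
Let $\M\in\mathcal P$, and define $\mathcal R$ using the presentation in Lemma \ref{parents}. Then $k_0=O(V)$, and $\mathcal R$ has $O(V)$ equations. Put
\[
\varpi_j=2p_jm_j'\,dm_j+2q_j\ell_j'\,d\ell_j .
\]
Let $\mathbf J$ be the matrix whose rows are the $\varpi_j$ and the differentials of the equations of $\mathcal R$.

\begin{lemma}\label{compact}
There are $D\le\exp(V^{O(1)})$ and a compact set $\mathcal C\subset\mathcal R$ of complexity $(D,D)$ with the following properties. Every point of $\mathcal C$ lies over $\B'$. Every $a$ with $|a|\le V^{-4}$ has a point of $\mathcal C$ over it. At each point of $\mathcal C$, for all nonzero integer vectors $(p_j,q_j)$, some minor of $\mathbf J$ of order $k_0-3$ has modulus at least $e^{-D}$.
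\end{lemma}

\begin{proof}
Consider the subset of $\mathcal R$ where all $|m_j^2-1|,|\ell_j^2-1|\le V^{-3}$. Let $\mathcal C_0$ be its connected component containing the complete structure. The inequalities $|u_j|,|v_j|\le2V^{-3}$ imply $|a|=O(V^{-2})$. So the points of the subset which lie over $\B'$ and satisfy these inequalities form an open and closed part of it. Hence $\mathcal C_0$ lies over $\B'$ and is compact modulo conjugation. It contains all points over $|a|\le V^{-4}$.

Consider the numbers $\Lambda$ such that each point of $\mathcal C_0$ is conjugate to one of norm at most $\Lambda$. They form a nonempty set, obtained from $\mathcal C_0$ by a bounded number of projections and Boolean operations. By Theorem \ref{QE}(1), it contains an integer $\Lambda$ with $\log\Lambda\le\exp(V^{O(1)})$. Let $\mathcal C$ be the part of $\mathcal C_0$ of norm at most $\Lambda$.

On the tangent space of $\B$ we have $\varpi_j=z_j\,da_j+\bar z_j\,db_j$. These forms are independent over $\B'$, since $\|\partial b/\partial a\|<1$. So $\mathbf J$ has rank $k_0-3$ on $\mathcal C$ for all real unit vectors $(p_j,q_j)$. The sum of the squared moduli of the minors has a positive minimum on this compact set, and Theorem \ref{QE}(1) bounds it from below as required. A nonzero minor contains all the rows $\varpi_j$, so lengthening the vectors only increases it.
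\end{proof}

Fix one such minor $\mathcal J$. It uses all the $\varpi_j$ and $k_0-3-n$ equations of $\mathcal R$, and omits three coordinates. Choose some of the cusps, let $x$ be the list of their coefficients $p_j,q_j$, and fix nonzero integer coefficients on the others. Consider the following system in $\mathbf r\in\C^{k_0}$, $u,v\in\C^n$ and $\kappa\in\C$. The selected equations and the three omitted coordinates are constant, and
\begin{equation}\label{ode}
\varpi_j=-u_j\,dp_j-v_j\,dq_j,\quad du_j=2m_j'\,dm_j,\quad dv_j=2\ell_j'\,d\ell_j,\quad d\kappa=-\kappa^2d\mathcal J .
\end{equation}
Solve for the differentials by Cramer's rule, writing $\kappa$ for $1/\mathcal J$. Take a second copy in starred variables, and put $y=(\mathbf r,u,v,\kappa,\mathbf r^*,u^*,v^*,\kappa^*)$. The system and the form \eqref{omega} become
\begin{equation}\label{AB}
dy=\sum_l\mathsf A_l(x,y)\,dx_l,\qquad \omega=\sum_l\mathsf B_l(x,y)\,dx_l,
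\end{equation}
where $\mathsf A_l,\mathsf B_l$ have integer coefficients.

Call $(x,y)$ \emph{admissible} if $x$ is real, $\mathbf r\in\mathcal C$, $\kappa\mathcal J=1$, the starred variables are the conjugates of the others, and $\im(\bar u_jv_j)>0$ for the chosen cusps. We do not require $u_j$ or $v_j$ to be a logarithm of $m_j^2$ or $\ell_j^2$. A solution through an admissible point keeps $\kappa\mathcal J=1$. It also stays in $\mathcal R$, since the selected equations define $\mathcal R$ locally.

\begin{lemma}\label{trans}
Let $(x,y)$ be admissible, and let $\Gamma$ be a smooth germ of a complex algebraic curve at $x$. Then $\omega$ does not vanish identically on the solution of \eqref{AB} over $\Gamma$ through $(x,y)$.
\end{lemma}

\begin{proof}
Let $t$ be a coordinate $x_l$ which is a local parameter on $\Gamma$. The coordinates of the solution generate over $\C$ a field $\mathcal K$ of meromorphic germs. It is stable under $\xi=d/dt$, and its field of constants is $\C$. We work with K\"ahler differentials of $\mathcal K$ over $\C$. Put
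\[
U=(u,v,u^*,v^*),\qquad G=(m^2,\ell^2,m^{*2},\ell^{*2}),\qquad\vartheta=dU-dG/G .
\]
The $4n$ components of $\vartheta$ are closed and annihilate $\xi$.

They span all forms annihilating $\xi$. Indeed, let $\xi'$ be a derivation which they annihilate. Subtracting a multiple of $\xi$, we may assume $\xi't=0$. Then $\xi'x=0$, because $\Gamma$ is algebraic. The selected equations, the omitted coordinates and the $p_ju_j+q_jv_j$ are constants. So $\xi'\mathbf r$ solves a homogeneous linear system with determinant $\mathcal J\ne0$. The same holds for the starred variables, and it follows that $\xi'=0$.

Choose a $\mathcal K$-basis $\vartheta_1,\vartheta_2,\dots$ from the components. Their Lie derivatives along $\xi$ vanish. Hence a combination of them with vanishing Lie derivative has constant coefficients. In particular, $\vartheta=\sum\vartheta_l\mathbf e_l$ with $\mathbf e_l\in\C^{4n}$. Let $W$ be the span of the $\mathbf e_l$.

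We claim that $W$ is defined over $\mathbb Q$ and contains the values of $\xi U$. Let $\lambda$ be a linear form vanishing on $W$. Write $\lambda=\sum\gamma_l\lambda_l$, with $\lambda_l$ integral and $\gamma_l$ linearly independent over $\mathbb Q$. Then $\sum\gamma_l\,d\log G^{\lambda_l}=d\lambda(U)$ is exact. Taking residues shows that every $G^{\lambda_l}$ is constant \cite{Ax}. So $\xi\lambda_l(U)=0$, the function $\lambda_l(U)$ is constant, and $\lambda_l$ vanishes on $W$. This proves the claim.

Let $\langle\ ,\ \rangle$ be the symplectic form $\sum_j(du_j\wedge dv_j-du_j^*\wedge dv_j^*)$ on $\C^{4n}$. Then
\[
\omega=-\langle U,dU\rangle+d\sum_j(u_jv_j^*-u_j^*v_j).
\]
The identity \eqref{lagr} holds on the component of $\mathcal R$ through the smooth point $\mathbf r$, and on its conjugate. So $\langle dU-\vartheta,dU-\vartheta\rangle=0$. Therefore $\alpha=\omega+2\langle U,\vartheta\rangle$ satisfies $d\alpha=\langle\vartheta,\vartheta\rangle$.

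Suppose that $\omega(\xi)=0$. Then $\alpha$ annihilates $\xi$ and has vanishing Lie derivative. It is thus a constant combination of the $\vartheta_l$, and so it is closed. Hence $\langle\vartheta,\vartheta\rangle=0$, which says that $W$ is isotropic.

Let $\dot U\in W$ be the value of $\xi U$ at the initial point. Its conjugate also lies in $W$, so
\[
0=\frac1{2\ii}\langle\overline{\dot U},\dot U\rangle=\sum_j\im(\overline{\dot u_j}\,\dot v_j)-\sum_j\im(\overline{\dot u_j^*}\,\dot v_j^*).
\]
Here $(\dot u,\dot v)$ is a tangent vector at a point of $\B'$, and $(\dot u^*,\dot v^*)$ is the conjugate of one. Lemma \ref{chart}(2) forces $\dot U=0$. Now \eqref{ode} gives $u_j\dot p_j+v_j\dot q_j=\bar u_j\dot p_j+\bar v_j\dot q_j=0$. Since $\im(\bar u_jv_j)\ne0$ for the chosen cusps, $\dot x=0$. This contradicts $\dot t=1$.
\end{proof}

\subsection{Equations of small height}
Return to weighted variables $x_1,\dots,x_r$. Call an irreducible variety $Y\subset\C^r$ a \emph{$d$-component} if it is a component of the zero set of some polynomials of weight at most $d$. Call $S\subset Y$ \emph{$t$-dense} if every polynomial of weight at most $t$ vanishing on $S$ vanishes on $Y$.

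\begin{lemma}\label{small}
There is $C_0\le2^{O(r)}$ with the following property. Let $Y$ be a $d$-component of dimension $m$. Suppose it has a $C_0d$-dense set $S$ of integer points with $|x_l|\le e^{2w_l}$. Then $I(Y)$ contains $r-m$ integer polynomials, of weight at most $C_0d$ and with coefficients at most $e^{C_0d}$, whose differentials are independent at the generic point of $Y$.
\end{lemma}

\begin{proof}
Let $\theta$ be any vector field with coefficients in $\C(Y)$ which is not tangent to $Y$. Consider the ideal $\mathfrak q=\{P\in I(Y):\theta P=0\text{ on }Y\}$. It suffices to find a polynomial with the stated bounds in $I(Y)\setminus\mathfrak q$. Put $t=8r^2d$. We first find $P_0\in I(Y)\setminus\mathfrak q$ of weight at most $t$, with no condition on its coefficients.

Substitute $x_l=\gamma_l+z_l^{w_l}$, where $x_l-\gamma_l\notin I(Y)$. The preimage $X$ of $Y$ is a union of $m$-dimensional components of a set defined in degree at most $d$. The field $\theta$ lifts to $X$ and defines an ideal $\tilde{\mathfrak q}\supset I(X)^2$ in the same way. Choose $r-m$ polynomials of degree at most $d$ which vanish on $X$ and define it set-theoretically at its generic points. Their squares lie in $\tilde{\mathfrak q}$.

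Take generic linear coordinates, and extend scalars to the field of rational functions in the first $m$ of them. The quotient by $\tilde{\mathfrak q}$ then has dimension $2\deg X$. By Theorem \ref{hilb}(2), it has a basis of monomials of degree at most $2rd$. Multiplying these by monomials in the first $m$ coordinates gives
\[
H_{\tilde{\mathfrak q}}(t)\ge2\deg X\binom{t-2rd+m}{m}\ge\frac32\deg X\binom{t+m}{m}>H_X(t).
\]
So there is $\tilde P\in I(X)\setminus\tilde{\mathfrak q}$ of degree at most $t$. Write $\tilde P=\sum z^\alpha P_\alpha(x)$ with $0\le\alpha_l<w_l$. Since $X$ is invariant under the covering group, every $P_\alpha$ lies in $I(Y)$. One of them is not in $\mathfrak q$, and we take it as $P_0$.

For any polynomial $R$ we have $\theta(P_0R)=R\,\theta P_0$ on $Y$. With \eqref{doubling}, this gives
\[
H_{\mathfrak q}(2t)\ge H_Y(2t)+H_Y(t)\ge(1+2^{-r})H_Y(2t).
\]
Choose $H_{\mathfrak q}(2t)$ monomials of weight at most $2t$ which are independent modulo $\mathfrak q$. Form their combinations with integer coefficients in $[0,T]$. By density, the restriction of such a combination to $Y$ is determined by its values at $H_Y(2t)$ fixed points of $S$. These values are integers of modulus at most $Te^{(2r+4)t}$. For $\log T=2^r(2r+6)t$, two combinations therefore agree on $Y$. Their difference is the required polynomial.
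\end{proof}

\subsection{A multiplicity estimate at generic points}
The next lemma adapts Gabrielov's estimate \cite{Ga}. Its bound does not depend on the base curve, or on the degrees along that curve.

\begin{lemma}\label{mult}
Let $\Gamma$ be a smooth affine complex curve, with an algebraic vector field $\eta$ and a regular function $t$ such that $\eta t$ has no zeros. Let $\xi$ be an algebraic lift of $\eta$ to $\Gamma\times\C^k$, and let $f$ be a regular function there. Suppose that $f$ and the coefficients of $\xi$ have degree at most $D\geq2$ in $y\in\C^k$. Then, over all but finitely many points of $\Gamma$, the order of vanishing of $f$ along a trajectory of $\xi$ is either infinite or at most $\sigma=(kD)^{O(k)}$.
\end{lemma}

\begin{proof}
Put $f_\epsilon=f+\epsilon g(t)$, where $\deg g\le k+2$, and let
\[
X_s=\{f_\epsilon=\xi f_\epsilon=\dots=\xi^{s-1}f_\epsilon=0\}\subset\Gamma\times\C^k\times\C_\epsilon .
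\]
At a point with $\epsilon\ne0$, the equations of $X_{k+3}$ determine the $k+3$ coefficients of $g$. The ambient space has dimension $k+2$. So for generic $g$ we have $X_{k+3}\subset\{\epsilon=0\}$. By the formula of Gabrielov and Khovanskii \cite[Theorem $1'$]{Ga}, a finite order of vanishing at a point equals $\sum_{s\le k+2}\chi(\mathcal F_s)$. Here $\mathcal F_s$ is the Milnor fiber at that point, the intersection of $X_s$ with a small ball and with a much smaller nonzero level of $\epsilon$.

Choose an algebraic Whitney stratification of $X_s$ in which $\epsilon=0$ is a union of strata and Thom's condition holds for $\epsilon$. Discard the finitely many critical values of the projections to $\Gamma$ of the strata in $\epsilon=0$. The fiber over any remaining point of $\Gamma$ is transverse to these strata. Restricting to a transverse slice does not change the cohomology of the Milnor fiber \cite[\S4.3]{Sc}. The Milnor fiber of the slice is cut out in a ball of $\C^k$ by equations of degree at most $(k+2)D$. The Thom--Milnor bound gives $|\chi(\mathcal F_s)|\le(kD)^{O(k)}$.
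\end{proof}

\section{A counting theorem}\label{count}

Fix integers $k\ge r\geq1$ and $D\ge2$, and weights $w_1,\dots,w_r$. Put $h=\max w_l$. Let $S\subset\Z^r$ be a set of points with $|x_l|\le e^{2w_l}$, and let $\mathcal N$ be the union of the open unit polydiscs centered at them. Let $F$ be holomorphic on $\mathcal N$, with $|F|\le1$. We make three assumptions.

\begin{enumerate}
\item[(A)] For each $t\ge h$ there is $\mathcal D:\mathcal N\to\C^*$ such that every power $F^i$, $i\ge0$, is within $e^{-t}$ on $\mathcal N$ of $\Pi/\mathcal D$, for some polynomial $\Pi$ of weight at most $Dt$.
\item[(B)] There are integer polynomial maps $\mathsf A_l:\C^{r+k}\to\C^k$ and $\mathsf B_l:\C^{r+k}\to\C$, and a compact set $\mathcal U\subset\R^r\times\C^k$, all of complexity $(D,Dh)$, with the following property. At each $x\in S$ there is a holomorphic germ $\psi$ with $(x,\psi(x))\in\mathcal U$ and
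\[
d\psi=\sum_l\mathsf A_l(\cdot,\psi)\,dx_l,\qquad dF=\sum_l\mathsf B_l(\cdot,\psi)\,dx_l .
\]
\item[(C)] Let $(x,y)\in\mathcal U$, and let $\Gamma$ be a smooth germ of an algebraic curve at $x$. Then $\sum\mathsf B_l\,dx_l$ does not vanish identically on the solution of $dy=\sum\mathsf A_l\,dx_l$ over $\Gamma$ through $(x,y)$.
\end{enumerate}

These assumptions pass to subsets of $S$. In this section, $a\ll b$ means $a\le D^{k^{O(1)}}b$.

\begin{theorem}\label{counting}
There is $C\ll1$, depending only on $D$ and $k$, such that if $|F|\le e^{-Ch}$ on $S$, then
\[
|S|\le\bigl(Ch/\min_lw_l\bigr)^{2r^3}.
\]
\end{theorem}

The following proposition is the inductive step. It is linear in $d$.

\begin{proposition}\label{step}
There is $C_1\ll1$ with the following property. Let $d\ge h$, and let $Y\supset S$ be a $d$-component of positive dimension. If $|F|\le e^{-C_1d}$ on $S$, then $S$ is not $C_1d$-dense in $Y$.
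\end{proposition}

\begin{proof}
Suppose that $S$ is $C_1d$-dense. The constant $C_1$ is chosen last, and no implied constant below depends on it.

\emph{Step 1: a vector field on $Y$.} Let $m=\dim Y$, and take $\Phi_1,\dots,\Phi_{r-m}$ from Lemma \ref{small}. After renumbering, their Jacobian $J$ with respect to $x_{m+1},\dots,x_r$ is not in $I(Y)$. We put $J=1$ if $m=r$. Near a point of $Y$ with $J\ne0$, the $\Phi_l$ define $Y$. Cramer's rule gives a polynomial vector field $\eta=\sum\eta_l\partial/\partial x_l$ which kills the $\Phi_l$ and $x_2,\dots,x_m$, and satisfies $\eta x_1=J$. Where $J\ne0$, its trajectories are smooth algebraic curves. Put
\[
\xi=\sum_l\eta_l\Bigl(\frac{\partial}{\partial x_l}+\mathsf A_l\cdot\frac{\partial}{\partial y}\Bigr),\qquad f=\sum_l\eta_l\mathsf B_l,\qquad f_s=\xi^sf .
\]
Let $\sigma\ll1$ be given by Lemma \ref{mult}. For $s\le\sigma$, the integer polynomial $f_s$ has degree $\ll1$ in $y$. Its weight in $x$ and the logarithms of its coefficients are $\ll d$.

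\emph{Step 2: the exceptional points.} Treat $x$, and the coefficients of $f_0,\dots,f_\sigma$ as polynomials in $y$, as independent parameters. Apply Theorem \ref{QE}(2) to the real and imaginary parts of the $f_s$ and to the polynomials defining $\mathcal U$. Then substitute the actual coefficients. This gives $\ll1$ polynomials in $x$, each of weight $\ll d$. Let $Q$ be the product of $J$ and those of them which are not in $I(Y)$. Then $Q\notin I(Y)$, and $Q$ has weight $\ll d$.

Let $x\in S$ with $Q(x)\ne0$. We claim that $f_0,\dots,f_\sigma$ have no common zero in the fiber $\mathcal U_x$. Otherwise, by the choice of $Q$, they have one over every real point of $Y$ near $x$. This includes a real arc of the trajectory of $\eta$ through $x$. At these zeros the order of $f$ along $\xi$ exceeds $\sigma$, and it is finite by (C). This contradicts Lemma \ref{mult}.

\emph{Step 3: a lower bound for $F$.} Keep $x$ as in Step 2. The function $\sum_{s\le\sigma}|f_s(x,\cdot)|^2$ has a positive minimum on the compact set $\mathcal U_x$. Since $x$ is an integer point, this function and this set have complexity $(D',T')$ with $D'\ll1$ and $T'\ll d$. By Theorem \ref{QE}(1), the minimum is at least $e^{-T''}$ with $T''\ll d$.

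The trajectory $\phi$ of $\eta$ with $\phi(0)=x$ is holomorphic on a closed disc $|\zeta|\le\delta$ with $\log(1/\delta)\ll d$, and maps it into $Y\cap\mathcal N$. By (B), we have $(F\circ\phi)^{(s+1)}(0)=f_s(x,\psi(x))$. Cauchy's inequality gives
\[
\max_{|\zeta|\le\delta/2}|F\circ\phi|\ge e^{-C_2d},\qquad1\le C_2\ll1 .
\]
The function $\log|F\circ\phi|$ is subharmonic and nonpositive, and the Poisson kernel at a point with $|\zeta|\le\delta/2$ is at least $1/3$. Therefore
\begin{equation}\label{mean}
\frac1{2\pi}\int_0^{2\pi}\log|F(\phi(\delta e^{\ii\theta}))|\,d\theta\ge-3C_2d .
\end{equation}

\emph{Step 4: an auxiliary function.} Put
\[
\lambda=D(r+8)+1,\qquad E=(2r+20)\lambda^r,\qquad t=\lceil3EC_2d\rceil+1,\qquad H=H_Y(t).
\]
Choose $H$ monomials of weight at most $t$ which are independent on $Y$. Consider the functions $G=\sum_{i<E}P_iF^i$, where each $P_i$ is a combination of these monomials with integer coefficients in $[0,e^t]$. There are more than $e^{EHt}$ choices. On $\mathcal N$ we have $\sum|P_i|\le e^{(r+5)t}$.

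Apply (A) with parameter $(r+8)t$. Each $G$ is then within $e^{-3t}$ of a function $\Pi/\mathcal D$, with $\Pi$ of weight at most $\lambda t$. By \eqref{doubling}, such functions on $Y\cap\mathcal N$ form a complex vector space of dimension at most $\lambda^rH$. Its ball of radius $2e^{(r+5)t}$, in the supremum norm, is covered by at most
\[
\bigl(5e^{(r+8)t}\bigr)^{2\lambda^rH}\le e^{EHt}
\]
balls of radius $e^{-3t}$. Subtract two choices whose approximations lie in the same ball. We obtain integer polynomials $P_i$, not all zero, such that $|G|\le e^{-t}$ on $Y\cap\mathcal N$.

\emph{Step 5: the contradiction.} Let $i$ be least with $P_i\ne0$, and write $G=F^iG_i$. The polynomial $P_iQ$ has weight $\ll d$ and is not in $I(Y)$. For a suitable $C_1\ll1$, density gives $x\in S$ with $P_i(x)Q(x)\ne0$. As $P_i(x)$ is an integer,
\[
|G_i(x)|\ge1-e^{(r+5)t}|F(x)|\ge1/2 .
\]
On the other hand, the subharmonicity of $\log|G_i\circ\phi|$ and \eqref{mean} give
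\[
\log|G_i(x)|\le-t+3EC_2d\le-1 .
\]
These two bounds are incompatible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counting}]
Put $d_j=C_1^jh$ and $C=2C_1^r$. Let $\Delta=d_r/\min w_l$, which bounds the ordinary degree of a polynomial of weight at most $d_r$. We construct $S=S_0\supset\dots\supset S_r$ and algebraic sets $X_j\supset S_j$, starting with $X_0=\C^r$. The set $X_j$ will be defined in weight at most $d_j$, and will have dimension at most $r-j$ at each point of $S_j$.

By B\'ezout's inequality, the degrees of the components of $X_j$ add up to at most $\Delta^r$. For each component $Y$, choose a polynomial of degree at most $\deg Y$ which vanishes on $Y$ and at no point of the finite set $S\setminus Y$. These polynomials have at most $(\Delta^r+1)^r$ zero patterns \cite{He}. So there is $S_{j+1}\subset S_j$, with $|S_{j+1}|\ge(2\Delta)^{-r^2}|S_j|$, whose points all lie on the same components.

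For each of these components $Y$ of positive dimension, Proposition \ref{step} gives a polynomial of weight at most $d_{j+1}$ which vanishes on $S_{j+1}$ but not on $Y$. Add these polynomials to the equations of $X_j$ to obtain $X_{j+1}$.

The points of $S_r$ are isolated in $X_r$, so $|S_r|\le\Delta^r$. Hence $|S|\le(2\Delta)^{r^3+r}$.
\end{proof}

\section{Proof of the main theorem}\label{pf}

Theorem \ref{main} follows from Theorem \ref{spacing}. Given finitely many manifolds of volume $v$, choose $s$ below all their systoles.

\begin{proof}[Proof of Theorem \ref{spacing}]
At the cost of increasing $A$, we may assume that $V$ is a large integer and that the volumes are at most $V-1$. Let $\nu$ be a point of the interval. By Lemma \ref{parents}, it is enough to fix $\M\in\mathcal P$ and bound by $\exp(V^{O(1)})$ the number of fillings $c$ such that
\[
L_j\ge e^{V^2}\text{ for all }j,\qquad|\vol\M(c)-\nu|\le s^K,\qquad\M(c)\text{ has systole at least }s.
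\]
Here $K$ is any number exceeding a threshold $\exp(V^{O(1)})$ determined below. Losing a factor $n!$, we may also assume $L_1\le\dots\le L_n$. Let $\mathcal S$ be this set of fillings.

The $j$-th core has length at most $8L_j^{-2}$, by Lemma \ref{chart}. So every finite $L_j$ satisfies $L_j^2\le8/s\le s^{-4}$, and
\begin{equation}\label{error}
s^K\le L_j^{-K/2}.
\end{equation}
Define integers $g_0=V^2$ and $g_{i+1}=\lfloor(1+\varepsilon)g_i\rfloor$, where $\varepsilon=1/(100V)$. For finite $c_j$, let $w_j$ be the largest $g_i$ not exceeding $\log L_j$. Then \eqref{weights} holds.

\emph{Claim.} Fix $j_0<n$ and finite slopes $c_1,\dots,c_{j_0}$. There is a list of at most $\exp(V^{O(1)})$ nonempty strings $(c_{j_0+1},\dots,c_{j_1})$ with the following property. Every $c\in\mathcal S$ which begins with $c_1,\dots,c_{j_0}$, and has $c_{j_0+1}\ne\infty$, continues with a string on the list.

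Starting from $j_0=0$, we reach any element of $\mathcal S$ by at most $n\le V$ applications of the claim. So the claim implies the theorem.

\emph{Proof of the claim.} Write $\M_j$ for the manifold obtained by filling $c_1,\dots,c_j$ only. By Lemma \ref{chart}(3) and \eqref{error},
\[
L_{j_0+1}^{-2}\le\vol\M_{j_0}-\nu\le14V L_{j_0+1}^{-2}.
\]
The middle term is fixed. So $w_{j_0+1}$ has at most two possible values.

Below we apply Theorem \ref{counting} with $k=O(V)$ and $D\le\exp(V^{O(1)})$, both depending only on $V$. Let $2\le C\le\exp(V^{O(1)})$ be the resulting constant, and assume $K\ge4C$. Let $j_1>j_0$ be the first index such that $j_1=n$, or $c_{j_1+1}=\infty$, or $w_{j_1+1}>Cw_{j_1}$. Put $h=w_{j_1}$. Then
\begin{equation}\label{ratio}
h\le C^Vw_{j_0+1},\qquad8\,|\vol\M_{j_1}-\nu|\le8\bigl(13Ve^{-2Ch}+e^{-Kh/2}\bigr)\le e^{-Ch}.
\end{equation}
There are $\exp(V^{O(1)})$ possibilities for $j_1$ and the weights $w_{j_0+1},\dots,w_{j_1}$. Fix one. Let $S\subset\Z^r$, $r=2(j_1-j_0)$, be the set of strings $x=(c_{j_0+1},\dots,c_{j_1})$ which occur with these data. Their coordinates satisfy $|p_j|,|q_j|\le e^{2w_j}$.

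By \eqref{lagr}, $\Theta$ is a holomorphic function of $(a,a^*)\in\B\times\B$. Using Lemma \ref{approx}(1), define
\[
F=8\ii\bigl(\Theta(a,a^*)+\vol\M-\nu\bigr)
\]
on $\Omega$, and restrict it to the slice where $c_1,\dots,c_{j_0}$ have their fixed values. If $S$ is nonempty, then $|F|\le1$ on $\Omega$, because $a$, $a^*$ and $\vol\M-\nu$ are all $O(Ve^{-V^2/2})$. By \eqref{ratio}, we have $|F|\le e^{-Ch}$ on $S$. Lemma \ref{approx}(2), applied to the powers of $F$, gives (A).

For (B) and (C), use the system of Section \ref{system}, with the cusps $j_0+1,\dots,j_1$ chosen. On the earlier cusps use the fixed slopes, whose entries are at most $e^{2h}$. On the later cusps use $(p_j,q_j)=(1,0)$. There \eqref{ode} keeps $u_j$ constant, in agreement with $a_j=0$.

For $x\in S$, Lemma \ref{compact} gives a point $\mathbf r\in\mathcal C$ over $a(x)$, and a minor $\mathcal J$ of modulus at least $\exp(-\exp(V^{O(1)}))$ there. There are $\exp(O(V))$ minors, so after splitting $S$ we may assume that $\mathcal J$ is the same for all $x$. By the implicit function theorem, the holomorphic family $a(\cdot)$ lifts through $\mathbf r$ with the three omitted coordinates constant. Together with $u$, $v$, $\kappa=1/\mathcal J$ and the conjugate family, this lift is a germ $\psi$ solving \eqref{AB}. Along it, $dF=\omega$.

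Let $\mathcal U$ be the set of admissible points with $|x|,|u|,|v|,|\kappa|\le\Lambda$, and with $\im(\bar u_jv_j)\ge1/\Lambda$ on the chosen cusps. This set is compact. By Lemma \ref{chart}(3), it contains every $(x,\psi(x))$ for an integer $\Lambda$ with $\log\Lambda\le\exp(V^{O(1)})h$. By Lemmas \ref{parents} and \ref{compact}, the set $\mathcal U$ and the polynomials $\mathsf A_l,\mathsf B_l$ have complexity $(D,Dh)$ with $D\le\exp(V^{O(1)})$. Thus (B) holds, and (C) is Lemma \ref{trans}.

Theorem \ref{counting} and \eqref{ratio} now give $|S|\le(C^{V+1})^{2r^3}\le\exp(V^{O(1)})$. This proves the claim and the theorem.
\end{proof}

\section{Conjectures}\label{conj}

Theorem \ref{main} does not determine the best exponent. The known examples, and the results of \cite{BGLM,BGLS}, suggest that \eqref{lower} is the true order of growth.

\begin{conjecture}
There is an absolute constant $C$ such that $N(v)\le V^{CV}$ whenever $v\le V$ and $V\ge2$.
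\end{conjecture}

Our method does not reach this. With $n$ cusps, the auxiliary polynomials have degree exponential in $n$. They say nothing about slopes of length less than $e^n$, and there are about $\exp(2n^2)$ tuples of such slopes. An exponent below $2$ would therefore need a new idea for slopes of moderate length.

The hyperbolic geometry in the proof is confined to Section \ref{prelim}, and the counting never uses the primitivity of the slopes. We expect the same bound for orbifolds.

\begin{conjecture}
For $V\ge2$, at most $\exp(V^{O(1)})$ conjugacy classes of lattices in $PSL_2(\C)$ have any given covolume $v\le V$.
\end{conjecture}

\begin{thebibliography}{99}
\bibitem{Ad} C. Adams, \emph{Volumes of $N$-cusped hyperbolic $3$-manifolds}, J. London Math. Soc. 38 (1988).
\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).
\bibitem{BPR} S. Basu, R. Pollack, M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.
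\bibitem{BGLS} M. Belolipetsky, T. Gelander, A. Lubotzky, A. Shalev, \emph{Counting arithmetic lattices and surfaces}, Ann. of Math. 172 (2010).
\bibitem{Bi} G. Binyamini, \emph{Point counting for foliations over number fields}, Forum Math. Pi 10 (2022).
\bibitem{BK} G. Binyamini, F. Kato, \emph{Rational points of rigid-analytic sets: a Pila--Wilkie type theorem}, arXiv:2203.10530.
\bibitem{BN} G. Binyamini, D. Novikov, \emph{Complex cellular structures}, Ann. of Math. 190 (2019).
\bibitem{BP} E. Bombieri, J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).
\bibitem{BGLM} M. Burger, T. Gelander, A. Lubotzky, S. Mozes, \emph{Counting hyperbolic manifolds}, Geom. Funct. Anal. 12 (2002).
\bibitem{Ch} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).
\bibitem{CP} M. Chardin, P. Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom. 8 (1999); erratum, 11 (2002).
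\bibitem{FPS} D. Futer, J. Purcell, S. Schleimer, \emph{Effective bilipschitz bounds on drilling and filling}, Geom. Topol. 26 (2022).
\bibitem{Ga} A. Gabrielov, \emph{Multiplicity of a zero of an analytic function on a trajectory of a vector field}, The Arnoldfest, Fields Inst. Commun. 24 (1999); arXiv:math/9702229.
\bibitem{Gr} M. Gromov, \emph{Hyperbolic manifolds (according to Thurston and J{\o}rgensen)}, S\'eminaire Bourbaki 546, Lecture Notes in Math. 842 (1981).
\bibitem{He} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983).
\bibitem{HK} C. Hodgson, S. Kerckhoff, \emph{The shape of hyperbolic Dehn surgery space}, Geom. Topol. 12 (2008); arXiv:0709.3566.
\bibitem{HM} C. Hodgson, H. Masai, \emph{On the number of hyperbolic $3$-manifolds of a given volume}, Contemp. Math. 597 (2013).
\bibitem{J} B. Jeon, \emph{On the number of hyperbolic Dehn fillings of a given volume}, arXiv:1812.04788.
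\bibitem{JO} B. Jeon, S. Oh, \emph{Hyperbolic Dehn filling, volume, and transcendentality}, arXiv:2308.11574.
\bibitem{Ko} E. Kolchin, \emph{Rational approximation to solutions of algebraic differential equations}, Proc. Amer. Math. Soc. 10 (1959).
\bibitem{Mi} C. Millichap, \emph{Factorial growth rates for the number of hyperbolic $3$-manifolds of a given volume}, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{NZ} W. Neumann, D. Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology 24 (1985).
\bibitem{PW} J. Pila, A. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. 133 (2006).
\bibitem{SS} G. Scheja, U. Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. 278/279 (1975).
\bibitem{Sc} J. Sch\"urmann, \emph{Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.
\bibitem{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1980.
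\bibitem{Wi} A. Wilkie, \emph{Rational points on definable sets}, in O-minimality and Diophantine geometry, Cambridge Univ. Press, 2015.
\end{thebibliography}

\end{document}
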